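# Non-Equilibrium Dynamics of the Infinite Coulomb Plasma of Rigid Charges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence and uniqueness for Newton's equations of infinitely many rigid charges in three dimensions, interacting by Coulomb forces in a uniform neutralizing background. The result holds for every initial state in an explicit phase space, which the dynamics preserves. No equilibrium, translation invariance or decay is assumed. Poisson gases with arbitrary bounded temperature and drift profiles are covered, as are all bounded distortions of a lattice. The motion is unique up to a common acceleration of all charges, which is a symmetry, and it is the limit of the dynamics in large periodic boxes.

## 1 Introduction

This paper concerns the time evolution of charges that fill space with positive density. Three systems enter the discussion. We abbreviate them SR, OCP$_\varrho$ and ML$_\varrho$.

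SR stands for Newton's equations for infinitely many particles with a short-range force. Non-equilibrium statistical mechanics requires solutions for a set of initial data that is not tied to one particular probability measure. Lanford [2] obtained these in one dimension, and Fritz and Dobrushin [3] in two. Three dimensions were reached by Caglioti, Marchioro and Pulvirenti [4], for bounded, positive potentials of finite range. Cavallaro, Marchioro and Spitoni [5] extended this to bounded potentials with an integrable power-law tail.

OCP$_\varrho$ is the one-component plasma, or jellium [6], made of rigid charges of shape $\varrho$. Its pair potential is bounded and equals the Coulomb potential once two charges do not overlap. The theory of SR does not apply. The force on a charge is not an absolutely convergent sum, and a local displacement changes the field instantly at all distances. Infinite Coulomb dynamics has been constructed in one dimension [7]. In three dimensions, the results on the Vlasov equation with infinite charge in [8, 9] require that the density decay, or approach a steady state, at infinity. To our knowledge, the Coulomb counterpart of [4] has remained open.

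ML$_\varrho$ is the Maxwell–Lorentz dynamics of finitely many rigid charges. Bauer, Deckert and Dürr [1] solved it for fields of infinite energy. They measure the field in $L^2$ with a polynomial weight, and they replace energy conservation by a Grönwall estimate that closes because the speeds are bounded.

Our a priori bound for OCP$_\varrho$ is also a Grönwall estimate with a speed limit, and we state it using all translates and large dilates of one weight from their class. Newtonian mechanics has no speed of light, so a speed limit must be proved together with the energy bound. The instantaneous transport of energy by the Coulomb field must also be controlled. For this we use the background: the long waves of the field perform plasma oscillations, and the stress that drives them has little effect at large scales. The resulting Grönwall estimate is sublinear.

Several other ingredients have precedents.

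- Local energies with logarithmic fluctuations, and the comparison of successive finite systems, come from [3, 4].
- Bounding speeds by time averages goes back to [4] and, for Vlasov–Poisson, to [10].
- Gaining decay by differentiating the field in time is analogous to Serfati's identity for the Euler equations [11].
- The invariance under accelerated frames is familiar from Newtonian cosmology.

As in [4, 5], the interaction must be bounded at short distances. Point charges and plasmas with several species are not covered.

## 2 Our Results

Fix a background density $b>0$ and a radial function $\varrho\in C_c^\infty(B_1)$ with $\varrho\ge0$ and $\int\varrho=1$. Here $B_R(y)$ is the open ball in $\mathbb R^3$ and $B_R=B_R(0)$. The equations of OCP$_\varrho$ are
$$
\ddot q_i=(\varrho*E)(q_i),\qquad \nabla\wedge E=0,\qquad \nabla\cdot E=\sum_i\varrho(\cdot-q_i)-b .
$$
We encode a configuration by the measure $\mu=\sum_i\delta_{(q_i,v_i)}$. We allow general measures, so the corresponding Vlasov equation is included. We write
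$$
\langle x\rangle=(1+|x|^2)^{1/2},\qquad \ell(x)=\log(e+|x|),
$$
and $\int_B\cdots d\mu$ denotes integration over $q\in B$.

**Definition 2.1 (States and Solutions).** A *state* is a Borel measure $\mu\geq0$ on $\mathbb R^3\times\mathbb R^3$ whose $q$-marginal $\nu$ is locally finite. Put $\rho=\varrho*\nu$. A *field* of $\mu$ is a smooth $E$ with $\nabla\wedge E=0$ and $\nabla\cdot E=\rho-b$.

A *solution* on an interval containing $0$ consists of a continuous function $E_t(x)$ and trajectories $q_t(z)$, for $z=(q,v)\in\operatorname{supp}\mu$, with two properties. First,
$$
\ddot q_t=F_t(q_t),\qquad F_t:=\varrho*E_t,\qquad (q_0,\dot q_0)=z .
$$
Second, $E_t$ is a field of the image $\mu_t$ of $\mu$ under $z\mapsto(q_t,\dot q_t)$.

A solution is *tempered* if, on each compact time interval, $|E_t(x)|\le C\ell(x)^\gamma$ for some $C$ and some $\gamma<2$. It is *normalized* if $F_t(0)=0$ for all $t$.

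For every $C^2$ curve $a_t$, the *change of frame*
$$
q_t\mapsto q_t-a_t,\qquad E_t\mapsto E_t(\cdot+a_t)-\ddot a_t \tag{1}
$$
maps solutions to solutions. It preserves the initial state if $a_0=\dot a_0=0$. Any tempered solution is normalized by choosing $\ddot a_t=F_t(a_t)$ with $a_0=\dot a_0=0$.

**Definition 2.2 (Phase Space).** Let $w(x)=(1+|x|^2)^{-2}$, which belongs to the weight class of [1], and let $w_{y,R}(x)=R^{-3}w((x-y)/R)$. Define
$$
W(y,R):=\inf_{u,c\in\mathbb R^3}\Big[\int w_{y,R}(q)\,|v-u|^2\,d\mu+\int w_{y,R}\,|E-c|^2\,dx\Big].
$$
The phase space $\mathcal H$ consists of the states that have a field for which
$$
\mathcal N(\mu):=\sup_{y,\ R\ge\ell(y)}W(y,R)+\sup_{(q,v)\in\operatorname{supp}\mu}\frac{|v|}{\ell(q)}<\infty .
$$

This field is unique up to a constant, since a harmonic function with bounded mean oscillation on large balls is constant. Examples of states in $\mathcal H$ are given in Section 3.

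**Definition 2.3 (Box States).** Let $L\ge3$. An *$(L,A_0)$-box state* is a state $\mu^L$ with the following properties:

- it is periodic under $10L\mathbb Z^3$ and has mean density $b$;
- its speeds are at most $A_0\log L$;
- its periodic field satisfies $W(y,R)\le A_0$ for all $y$ and all $R\ge\log L$.

It *approximates* $\mu$ if
$$
|\mu^L-\mu|\big(\{|q|\le L,\ |q-x|\le1\}\big)\le\tfrac12L^{-9/20}\qquad\text{for all }x. \tag{2}
$$

A box state is a finite measure on a torus with a smooth pair force. It therefore has a unique global periodic solution whose field has zero average [12].

Our two main results are the following. Constants may always depend on $b$ and $\varrho$.

**Theorem 2.4 (Global Existence and Uniqueness).** *Let $\mu\in\mathcal H$.*

(i) *(global existence) There is a normalized tempered solution on $\mathbb R$ with initial state $\mu$. For $|t|\le T$ it satisfies*
$$
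\mathcal N(\mu_t)\le C,\qquad |E_t(x)|\le C\ell(x)^{3/2},\qquad |q_t-q|+|\dot q_t|\le C\ell(q),
$$
*where $C$ depends only on $T$ and $\mathcal N(\mu)$.*

(ii) *(uniqueness) Every tempered solution with initial state $\mu$ arises from this one by a change of frame with $a_0=\dot a_0=0$. In particular, all relative positions and velocities are uniquely determined.*

(iii) *(flow) The maps $\mu\mapsto\mu_t$ form a one-parameter group on $\mathcal H$.*

**Theorem 2.5 (Locality and Thermodynamic Limit).** *For all $T,A_0\geq1$ there is an $L_0$ with the following property. Let $L\ge L_0$ and $\mathcal N(\mu)\le A_0$. Let $\mu'$ be either*

(i) *(locality) a state with $\mathcal N(\mu')\le A_0$ that coincides with $\mu$ on $\{|q|\le L\}$, or*

(ii) *(thermodynamic limit) an $(L,A_0)$-box state that approximates $\mu$.*

*Then, for $|t|\le T$, $|x|\le L$ and $z\in\operatorname{supp}\mu$ with $|q|\le L$, the normalized solutions obey*
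$$
|E_t(x)-E'_t(x)|\le L^{-1/3}\langle x\rangle,\qquad |q_t-q_t'|+|\dot q_t-\dot q'_t|\le L^{-1/3}\langle q\rangle. \tag{3}
$$

**REMARK 2.6.** Uniqueness needs some growth condition. Take the cold fluid $\mu=b\,dq\otimes\delta_{v=0}$ and set $q_t=M_tq$, with $M=\operatorname{diag}(m_1,1,m_3)$, $M_0=1$ and $\dot M_0=0$. Then $E=\ddot MM^{-1}x$ gives a solution whenever $\ddot m_1/m_1+\ddot m_3/m_3=b/(m_1m_3)-b$. For short times $m_1$ can be chosen freely.

Section 2.1 collects the tools, and Sections 2.2 and 2.3 contain the proofs. Approximating box states are constructed in Appendix A.

### 2.1 The Weighted Energies

Let $g(x)=(4\pi|x|)^{-1}$, $\varrho_r=r^{-3}\varrho(\cdot/r)$ and $g_r=g-\varrho_r*g$. By Newton's theorem $g_r$ vanishes outside $B_r$. Moreover $-\Delta g_r=\delta-\varrho_r$ and $|\nabla g_r|\lesssim|x|^{-2}$. Every field therefore satisfies
$$
E-\varrho_r*E=-\nabla\phi_r,\qquad \phi_r:=g_r*(\rho-b)=\sum_k\partial_kg_r*E_k. \tag{4}
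$$
We use Gauss' law in the form
$$
\int\psi\rho=b\int\psi-\int\nabla\psi\cdot(E-c), \tag{5}
$$
for Lipschitz functions $\psi$ of compact support and $c\in\mathbb R^3$.

For $B=B_R(y)$ let $u_B$ be the $\mu$-average of $v$ over $B$, and let $c_B$ be the average of $E$ over $B$. Put
$$
V(y,R):=R^{-3}\Big(\int_B|v-u_B|^2d\mu+\int_B|E-c_B|^2dx\Big).
$$
Clearly $V\le4W$, and
$$
W(y,R)\le(R'/R)^3\,W(y,R')\qquad\text{for }R\le R'. \tag{6}
$$
A change of frame only translates $V$ and $W$ in $y$.

**Lemma 2.7 (Consequences of Gauss' Law).**

(i) *For all $x$ and $c$,*
$$
\nu(B_2(x))+|E(x)-c|\lesssim1+\int_{B_4(x)}|E-c| .
$$

(ii) *There is a $C_0$ with the following property. Let $A\ge1$ and $R\ge C_0A^{1/2}$, and suppose $V(y,\beta)\le A$ for all $\beta\ge R$. Then $W(y,R)\lesssim A$. Every ball $B'\supset B=B_R(y)$, of radius $R'$, satisfies $\nu(B')\asymp R'^3$ and*
$$
|u_B-u_{B'}|+|c_B-c_{B'}|\lesssim A^{1/2}\log(2R'/R). \tag{7}
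$$

*Proof.* (i) Apply (5) with $\psi=1$ on $B_3(x)$ and $\psi$ supported in $B_4(x)$. This bounds $\nu(B_2(x))$, and hence $\rho$ on $B_1(x)$. Then use (4) with $r=1$.

(ii) Apply (5) with cutoffs at scale $R'$ that lie inside and around $B'$. The first term on the right is of order $R'^3$, and the second is $O(A^{1/2}R'^2)$. Hence $\nu(B')\asymp R'^3$.

By Schwarz's inequality, the averages over $B_\beta(y)$ and $B_{2\beta}(y)$ now differ by $O(A^{1/2})$. So do those over $B'$ and $B_{2R'}(y)$. This gives (7). Finally, choosing $(u,c)=(u_B,c_B)$ gives $W(y,R)\lesssim\sum_{k\ge0}2^{-k}(1+k)^2A$. ∎

**Lemma 2.8 (Plasma Oscillations).** *Consider a periodic solution in any frame. Let $\zeta\in C_c^\infty$ vanish outside $B_\beta$, and put $m(t)=\int\zeta(\rho_t-b)$. Then*
$$
|\ddot m+bm|\lesssim\|\nabla^2\zeta\|_\infty\Big(\int_{B_{\beta+2}}|v|^2d\mu_t+\int_{B_{\beta+2}}(|E_t|^2+\rho_t^2)\Big).
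$$

*Proof.* By the equations of motion,
$$
\ddot m=\int v\cdot\nabla^2(\varrho*\zeta)(q)\,v\,d\mu_t+\iint\varrho(x-q)\,E(x)\cdot\nabla(\varrho*\zeta)(q)\,dx\,d\mu_t .
$$
In the last term replace $\nabla(\varrho*\zeta)(q)$ by $\nabla\zeta(x)$. The error is at most $2\|\nabla^2\zeta\|_\infty\int_{B_{\beta+2}}\rho|E|$, and what remains is $\int\rho E\cdot\nabla\zeta$. Since $E$ is a field,
$$
\rho E=bE+\nabla\cdot\big(E\otimes E-\tfrac12|E|^2I\big). \tag{8}
$$
Integrate by parts and use $\int E\cdot\nabla\zeta=-m$. ∎

### 2.2 Proof of Global Existence and Uniqueness of OCP Solutions

We first bound the box dynamics uniformly in the size of the box (Lemma 2.9). We then compare two solutions whose initial states nearly agree in a large ball (Lemma 2.10). Throughout, $\lambda:=\log L$.

**Lemma 2.9 (A Priori Bound).** *For $T,A_0\ge1$ there is a $C$, independent of $L$, such that the solution of every $(L,A_0)$-box state satisfies, for $|t|\le T$,*
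$$
W_t(y,R)\le C\quad(R\ge\lambda),\qquad |E_t|\le C\lambda^{3/2}.
$$
*Moreover, every solution of $\ddot q=F_t(q)$ with initial speed at most $A_0\lambda$ has speed at most $C\lambda$.*

*Proof.* By time reversal we may take $t\ge0$. We choose $A$ large depending on $T$ and $A_0$, and then $K$ large depending on $A$. Put
$$
\tau=A^{-2},\qquad \Lambda_t=K\lambda e^{t/\tau}.
$$
Constants in $\lesssim$ may depend on $T$ and $A_0$, but not on $A$, $K$ or $L$. The symbol $\lessapprox$ allows in addition a fixed power of $\log A$.

Assume that the following hold on $[0,t_1]\subset[0,T]$.

- **(H1)** Every trajectory with initial speed at most $A_0\lambda$ has speed at most $\Lambda_t$.
- **(H2)** $W_t(y,R)\le A$ for all $y$ and all $R\ge\Lambda_t$.

Both hold strictly at $t=0$. The suprema involved are continuous in $t$, because a periodic solution has bounded density, velocities, $E$ and $\partial_tE$ on compact time intervals. It therefore suffices to improve both bounds by a factor $2$ at time $t_1$.

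The cell average of $E$ is zero. By (8), the cell average of $v$ is conserved. A ball of radius at least $20L$ contains a union of cells of comparable volume. Hence (7) gives
$$
|u_B|+|c_B|\lesssim A^{1/2}\lambda \tag{9}
$$
for every ball $B$ of radius at least $\Lambda_t$.

*Step 1: the speed limit.* Put $R=\Lambda_{t_1}$ and $r=\tau R$. Suppose a trajectory $q$ from (H1) has $|\dot q(t_1)|>R/2$. At time $\max(0,t_1-2\tau)$ its speed is at most $R/5$. So there is a last time $t_0<t_1$ with $|\dot q(t_0)-\dot q(t_1)|=R/10$.

The interval $J=[t_0,t_1]$ has length at most $2\tau$. On it $n\cdot\dot q\ge2R/5$, where $n$ is the direction of $\dot q(t_1)$. Put $B=B_R(q(t_0))$.

By (4), (9) and (H2), for $t\in J$,
$$
|F_t(q(t))|\lesssim A^{1/2}(\lambda+\tau^{-3/2})+\int_{|q(t)-q'|\le2r}\langle q(t)-q'\rangle^{-2}\,d\nu_t(q'). \tag{10}
$$
For a charge with trajectory $q'$ let $\delta=\min_J|q-q'|$. Only charges with $\delta\le2r$ contribute, and by (H1) they stay in $B$ during $J$.

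Call such a charge *fast* at time $t$ if $|\dot q'(t)|>R/5$. By (9), $|u_B|\le R/10$. So by (H2), the fast charges have total mass $\lesssim AR$ at each time.

Put $s=n\cdot(q-q')$. Then $\dot s\ge R/5$ when the charge is not fast, and $\dot s\ge-R$ always. Thus $1\le5\dot s/R+6\cdot1_{\rm fast}$. Since $\langle q-q'\rangle^{-2}\le2(\langle\delta\rangle^2+s^2)^{-1}$, we obtain
$$
\int_J\langle q-q'\rangle^{-2}dt\lesssim\frac1{R\langle\delta\rangle}+\big|\{t\in J:\ q'\text{ is fast}\}\big|. \tag{11}
$$

Next we bound the mass $N(\beta)$ of the charges with $\delta\le\min(\beta,2r)$, for $1\le\beta\le4r$. Let $D=\int_J|\dot q'-u_B(t)|\,dt$. By (H2), $\int D^2d\mu\lesssim\tau^2AR^3$ over these charges. Those with $D>R^{1/2}$ therefore have mass $\lesssim\tau^2AR^2$.

At time $t_0$, all the others lie within distance $d=\beta+R^{1/2}$ of the curve
$$
\Gamma=\Big\{q(t)-\int_{t_0}^tu_B(t')\,dt':\ t\in J\Big\},
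$$
whose length is at most $4r$. For large $K$ we have $d\le5r$.

Choose $\psi$ equal to $1$ within distance $d+1$ of $\Gamma$, vanishing beyond distance $3d$, with $|\nabla\psi|\le1/d$. Its support lies in $B$ and has volume $\lesssim rd^2$. Now (5) at time $t_0$ and (H2) yield
$$
N(\beta)\lesssim\tau^2AR^2+rd^2+d^{-1}(rd^2)^{1/2}(AR^3)^{1/2}\lesssim r\beta^2+A^{-1/2}R^2 .
$$
Summing $N(\beta)/\beta$ over dyadic $\beta$ gives $\int_{\delta\le2r}\langle\delta\rangle^{-1}d\mu\lesssim A^{-1/2}R^2$. With (10) and (11) we find, for large $K$,
$$
\frac R{10}\le\int_J|F_t(q(t))|\,dt\lesssim\tau A^{1/2}(\lambda+\tau^{-3/2})+A^{-1/2}R+\tau AR\lesssim A^{-1/2}R .
$$
This is impossible for large $A$. Hence (H1) holds at $t_1$ with $\Lambda_{t_1}/2$.

*Step 2: a local frame.* Now fix any $y$ and any $R\ge\Lambda_{t_1}$. Put $r=\tau R$ and $R'=R/\tau$. Pass to the frame defined by
$$
\ddot a_t=(\varrho_{R'}*E_t)(a_t),\qquad a_0=y,\qquad \dot a_0=u_{B_R(y)}\big|_{t=0},
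$$
and keep the same letters for the transformed solution. Then $(\varrho_{R'}*E_t)(0)=0$. Split the field as
$$
E^{(1)}=E-\varrho_r*E,\qquad E^{(2)}=(\varrho_r-\varrho_{R'})*E,\qquad E^{(3)}=\varrho_{R'}*E,
$$
and put $E^\flat=E^{(1)}+E^{(2)}$. By (H2), $|\nabla E^{(3)}|\lesssim A^{1/2}/R'$. Hence $|E^{(3)}|\lesssim1$ on $B_{3R}$.

Take a smooth $0\le\chi\le1$, equal to $1$ on $B_{2R}$ and supported in $B_{3R}$, with $|\nabla\chi|\lesssim1/R$. Define
$$
H(t)=R^{-3}\Big(\int\chi(q)|v|^2d\mu_t+\int\chi|E_t^\flat|^2\Big).
$$
At time zero Lemma 2.7 applies with the constant $4A_0$ to all radii $\ge r$. It gives $H(0)\lessapprox1$.

We work on the maximal interval in $[0,t_1]$, starting at $0$, on which $H\le A$. There $|u_{B_R}|\lesssim A^{1/2}$. Also $|c_{B_{R'}}|\lesssim A^{1/2}$ by the choice of frame. So (H2) and Lemma 2.7 give
$$
\int_{B_\beta}|v|^2d\mu_t+\int_{B_\beta}(|E|^2+\rho^2)\lessapprox A\beta^3\qquad(R\le\beta\le2R'). \tag{12}
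$$
In the original frame the average velocity in $B_R(a_t)$ is at most $\Lambda_t$. It differs from $\dot a_t$ by $O(A^{1/2})$, so $|\dot a_t|\le2\Lambda_t$. Thus all speeds in the new frame are at most $3\Lambda_t$. Since $\int_0^{t_1}\Lambda_t\,dt\le\tau R$, we also have $|a_t-y|\le2\tau R$.

*Step 3: the long waves.* Fix $x\in B_{3R}$ and a component $k$. By (4),
$$
m(t):=E^{(2)}_{t,k}(x)=\int\zeta(\rho_t-b),\qquad \zeta(x')=-\partial_k(g_{R'}-g_r)(x-x').
$$
The function $\zeta$ is smooth, vanishes outside $B_{R'}(x)$, and satisfies $|\nabla^i\zeta(x')|\lesssim(r+|x-x'|)^{-2-i}$. Lemma 2.8 and (12) give
$$
|\ddot m+bm|\lessapprox r^{-4}AR'^3=A\tau^{-7}R^{-1}\le1
$$
for large $K$.

At time zero, (7) gives $|m(0)|\lessapprox1$. It also gives $|u_{B_\beta(x)}|\lessapprox1$ for $r\le\beta\le4R'$. Summing over $O(\log A)$ dyadic radii,
$$
|\dot m(0)|=\Big|\int v\cdot\nabla(\varrho*\zeta)(q)\,d\mu_0\Big|\lesssim\sum_\beta\beta^{-3}\int_{B_\beta(x)}|v|\,d\mu_0\lessapprox1 .
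$$
Solving the oscillator equation, we conclude that
$$
|E^{(2)}|+|\partial_tE^{(2)}|\lessapprox1\quad\text{on }B_{3R}. \tag{13}
$$
The absence of any power of $A$ in (13) is what makes the next estimate sublinear.

*Step 4: the energy balance.* Let
$$
j=\int v\,\varrho(\cdot-q)\,d\mu_t,\qquad \bar\jmath=\int|v|\,\varrho(\cdot-q)\,d\mu_t .
$$
Then $\bar\jmath^{\,2}\le\rho\int|v|^2\varrho(\cdot-q)\,d\mu_t$. By (12) and Lemma 2.7(i), $\rho\lessapprox A^{1/2}R^{3/2}$ on $B_{4R}$. Hölder's inequality and (12) therefore give
$$
\|\bar\jmath\|_{L^{4/3}(B_{4R})}\lessapprox A^{3/4}R^{9/4},\qquad \int_{B_{4R}}|E|\,\bar\jmath\lessapprox A^{5/4}R^{15/4}. \tag{14}
$$
Put $Y=j+\partial_tE^\flat$. Differentiating $H$, and replacing $\chi(q)$ by $\chi(x)$ in the work term, we get
$$
R^3\dot H=\int|v|^2v\cdot\nabla\chi\,d\mu_t+O\Big(\frac1R\int_{B_{4R}}|E|\,\bar\jmath\Big)+2\int\chi\,\big(j\cdot E^{(3)}+Y\cdot E^{(2)}+Y\cdot E^{(1)}\big). \tag{15}
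$$
The first term is $\lessapprox A\Lambda_tR^2$. By (14), the second is $\lessapprox A^{5/4}R^{11/4}\le R^3$ for large $K$.

From (4) and $\partial_t\rho=-\nabla\cdot j$ we have
$$
\partial_tE^{(1)}=\nabla\nabla\cdot(g_r*j),\qquad \nabla\cdot Y=\nabla\cdot(\varrho_{R'}*j).
$$
Convolution with $\nabla^2g_r$ is a product of Riesz transforms composed with $1-\varrho_r*$. It is thus bounded on $L^{4/3}$ uniformly in $r$, and its kernel vanishes outside $B_r$. So (12)–(14) give
$$
\|Y\|_{L^{4/3}(B_{3R})}\lessapprox A^{3/4}R^{9/4},\qquad |\nabla\cdot Y|\lessapprox A^{1/2}/R'\ \text{ on }B_{3R}.
$$
Hence the terms of (15) containing $E^{(3)}$ and $E^{(2)}$ are $\lessapprox A^{3/4}R^3$.

For the last term we use $E^{(1)}=-\nabla\phi_r$. Since $\|\nabla g_r\|_{4/3}\lesssim r^{1/4}$, Young's inequality in (4) gives $\|\phi_r\|_{L^4(B_{3R})}\lessapprox r^{1/4}A^{1/2}R^{3/2}$. Therefore
$$
\Big|\int\chi\,Y\cdot E^{(1)}\Big|=\Big|\int\phi_r\,\nabla\cdot(\chi Y)\Big|\lessapprox\tau^{1/4}A^{5/4}R^3=A^{3/4}R^3 .
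$$
Altogether,
$$
\dot H\lessapprox A\Lambda_t/R+A^{3/4},\qquad\text{so}\qquad H\lessapprox1+\tau A+A^{3/4}.
$$
For large $A$ this gives $H\le A^{4/5}$. The interval chosen in Step 2 is thus all of $[0,t_1]$.

In the original frame $B_R(y)\subset B_{2R}(a_{t_1})$. Since $|E^{(3)}|\lesssim1$ there, $V_{t_1}(y,R)\lesssim A^{4/5}$. This holds for all $y$ and all $R\ge\Lambda_{t_1}$. Lemma 2.7(ii) then gives $W_{t_1}(y,R)\le A/2$ for large $A$.

So (H1) and (H2) hold on $[0,T]$. As $\Lambda_T$ is a fixed multiple of $\lambda$, (6) extends the bound on $W$ to all $R\ge\lambda$. The bound on $E$ follows from (9) and Lemma 2.7(i). ∎

The trajectory starting at rest at the origin has speed $O(\lambda)$ and acceleration $O(\lambda^{3/2})$. Lemma 2.9 therefore also holds for the normalized solution.

**Lemma 2.10 (Comparison).** *Fix $T,C_1\ge1$ and $\gamma\in[3/2,2)$, and let $L$ be large depending on these. Consider two normalized solutions on a subinterval of $[-T,T]$, with initial states $\mu^1,\mu^2$. Assume*
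$$
|E^i_t(x)|\le C_1\log^\gamma(L+|x|),\qquad |v|\le C_1\log^\gamma(L+|q|)\ \text{ on }\operatorname{supp}\mu^i,
$$
*and*
$$
|\mu^1-\mu^2|\big(\{|q|\le L,\ |q-x|\le1\}\big)\le L^{-9/20}\qquad\text{for all }x .
$$
*Then the fields and trajectories of the two solutions satisfy (3) for all $|x|\le L$ and all*
$$
z\in Z:=\{|q|\le L,\ |v|\le C_1\log^\gamma(2L)\}.
$$

*Proof.* Both $F^i$ and $\nabla F^i$ are $O(\log^\gamma(L+|x|))$, so the trajectories $q^i_t(z)$ exist for every $z$. Those starting in $Z$ move by $O(\lambda^\gamma)\le\lambda^2$. Charges starting at $|q|>L$ do not enter $B_{L/2}$.

By (5), balls of radius $1\le\beta\le8L$ centered in $B_{2L}$ have $\nu^i_t$-mass $\lesssim\beta^3+\beta^2\lambda^\gamma$. Summing over dyadic $\beta$ gives
$$
\int_{B_{2L}}\langle x-y\rangle^{-3}d\nu^i_t(y)\lesssim\lambda^\gamma\qquad(|x|\le2L). \tag{16}
$$
Put
$$
\xi=q^1-q^2,\qquad \omega(x)=\lambda^2+|x|,\qquad Q(t)=\sup_{z\in Z}\frac{|\xi_t(z)|}{\omega(q)} .
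$$
We claim that
$$
|E^1_t(x)-E^2_t(x)|\lesssim\omega(x)\big(\lambda^\gamma Q(t)+L^{-2/5}\big)\qquad(|x|\le2L). \tag{17}
$$
For $|x|\ge L/4$ this follows from the assumed bound on $E^i$.

Let $|x|\le L/4$. Put $r=L/8$ and $k=-\varrho*\nabla g_r$. Then $|\nabla^nk(x)|\lesssim\langle x\rangle^{-2-n}$ for $n\le2$, uniformly in $r$. By (4), and since $|\nabla\varrho_r*E^i|\lesssim\lambda^\gamma/L$ on $B_{L/4}$,
$$
E^i_t(x)-E^i_t(0)=\int G\,d\nu^i_t+O(\lambda^\gamma|x|/L),\qquad G(y):=k(x-y)-k(-y).
$$
The function $G$ is supported in $B_{L/2}$, so only labels in $Z$ contribute. For these,
$$
|G(q^1_t)-G(q^2_t)|\lesssim Q\,\omega(x)\sum_{i=1,2}\big(\langle x-q^i_t\rangle^{-3}+\langle q_t^i\rangle^{-3}\big). \tag{18}
$$
If $|q|\le10\,\omega(x)$, this follows from $|k(p)-k(p')|\lesssim|p-p'|(\langle p\rangle^{-3}+\langle p'\rangle^{-3})$. If $|q|>10\,\omega(x)$, the bound on $\nabla^2k$ shows that the left side is $\lesssim|x|\,|\xi|\,|q|^{-4}$, which again gives (18).

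Integrate (18) against the minimum of $\mu^1$ and $\mu^2$. By (16), the result is $O(\lambda^\gamma Q\,\omega(x))$.

The remaining part of each $\mu^i$ on $Z$ has, at time $t$, mass $\lesssim L^{-9/20}\lambda^6$ in every unit ball. We have $|G(y)|\lesssim\langle x-y\rangle^{-2}+\langle y\rangle^{-2}$ everywhere, and $|G(y)|\lesssim|x|\langle y\rangle^{-3}$ for $|y|\ge2\langle x\rangle$. This part therefore contributes $O(L^{-9/20}\lambda^7\langle x\rangle)$.

We have proved (17) up to the constant vector $E^1_t(0)-E^2_t(0)$. The normalization $\int\varrho\,(E^1_t-E^2_t)=0$ bounds this vector by the estimate just obtained on $B_1$. So (17) holds.

The equations of motion now give $|\ddot\xi|\lesssim\omega(q)(\lambda^\gamma Q+L^{-2/5})$. For $t\geq0$ we get
$$
Q(t)\le C\int_0^t(t-s)\big(\lambda^\gamma Q(s)+L^{-2/5}\big)ds,
$$
and negative times are symmetric. By Grönwall's lemma,
$$
Q(t)\le L^{-2/5}\cosh(C'T\lambda^{\gamma/2})=L^{-2/5+o(1)},
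$$
because $\gamma<2$. Together with (17) and the bound on $\ddot\xi$, this proves (3). ∎

*Proof of Theorem 2.4.* Assertion (i). For large dyadic $L$, let $\mu^L$ be the box states of Lemma A.1, and take their normalized solutions. We may assume $A_0\ge2\mathcal N(\mu)$.

Fix $T$. By Lemma 2.9, we can apply Lemma 2.10 to $\mu^L$ and $\mu^{2L}$ with $\gamma=3/2$, for all $L\ge L_0$. Summing (3) over dyadic $L$ shows that the fields, trajectories and velocities converge locally uniformly. The limits differ from the $L$-th approximation by at most $5L^{-1/3}\langle x\rangle$ for $|x|\le L$, and $5L^{-1/3}\langle q\rangle$ for $|q|\le L$, respectively.

Given $x$, choose the smallest dyadic $L\ge\max(L_0,\langle x\rangle^3)$. Then the error is at most $5$, and $\lambda\lesssim\ell(x)$. Lemma 2.9 gives $|E_t(x)|\lesssim\ell(x)^{3/2}$. In the same way, $|q_t-q|+|\dot q_t|\lesssim\ell(q)$.

The equation $\ddot q_t=F_t(q_t)$ and the normalization pass to the limit. For Gauss' law, note that only charges starting in $B_{C\lambda}$ reach a fixed compact set. On $B_{C\lambda}$ the following hold:

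- $\mu$ has mass $O(\lambda^3)$;
- $|\mu^L-\mu|$ has mass $O(L^{-9/20}\lambda^3)$;
- the two families of trajectories differ by $O(L^{-1/3}\lambda)$.

Hence $\rho^L_t\to\rho_t$ locally uniformly. So $E_t$ solves the field equations in distributions, and it is smooth by elliptic regularity.

It remains to bound $W_t$. Given $R\ge\ell(y)$, choose the smallest dyadic $L\ge\max(L_0,C(|y|+R)^3)$, with $C$ large. Then $\lambda\lesssim R$. For the charges that lie in $B_R(y)$ at time $t$, positions and velocities are within $O(1)$ of their box counterparts. The same holds for the field on this ball. Since $\mu\le2\mu^L$ on $\{|q|\le L\}$, Lemma 2.9 gives
$$
V_t(y,R)\lesssim1+V^L_t(y,C'R)\lesssim1 .
$$
Lemma 2.7(ii) and (6) turn this into $W_t(y,R)\lesssim1$. Finally $\ell(q)\lesssim\ell(q_t)$, so $\mathcal N(\mu_t)\lesssim1$.

Assertion (ii). Normalize the given tempered solution by (1). It remains tempered. On any compact time interval, Lemma 2.10 applies to it and to the solution from (i), with $\mu^1=\mu^2=\mu$ and every large $L$. Letting $L\to\infty$ shows that the two agree.

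Assertion (iii). A time shift of a normalized tempered solution is normalized and tempered, and $\mu_s\in\mathcal H$ by (i). Uniqueness gives $(\mu_s)_t=\mu_{s+t}$. ∎

### 2.3 Proof of Locality and of the Thermodynamic Limit

*Proof of Theorem 2.5.* By Theorem 2.4(i), the solution for $\mu$ satisfies the growth hypotheses of Lemma 2.10 with $\gamma=3/2$ and a constant $C_1(T,A_0)$. So does the solution for $\mu'$: in case (i) by the same theorem, and in case (ii) by Lemma 2.9. The hypothesis on the initial measures is trivial in case (i) and follows from (2) in case (ii). Lemma 2.10 now gives (3). ∎

## 3 States in the Phase Space

We check that $\mathcal H$ contains natural states far from equilibrium.

**Lemma 3.1 (Examples).**

(i) *Displace the points of $b^{-1/3}\mathbb Z^3$ by arbitrary uniformly bounded vectors, and give them arbitrary uniformly bounded velocities. The resulting state is in $\mathcal H$.*

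(ii) *Let the positions form a Poisson process of intensity $b$. Give the points independent velocities, whose laws may depend measurably on the position and satisfy $\mathbb E\,e^{|v|^2/M}\le M$ for a fixed $M$. The resulting state is almost surely in $\mathcal H$.*

*Proof.* (i) Move the background charge of each lattice cell along straight segments to the corresponding point. This writes $\rho-b=-\nabla\cdot P$ with $P$ bounded. A field is obtained from $P$ by second-order Riesz transforms, so it has bounded mean oscillation. By the John–Nirenberg inequality, $V(y,R)$ is bounded for $R\ge1$. Now use Lemma 2.7(ii) and (6).

(ii) The kernel $k=-\varrho*\nabla g$ is square integrable. So $E=k*(\nu-b)$ exists as a mean-square limit over finite boxes, and $\mathbb E|E(x)|^2=b\|k\|_2^2$.

We use the following inequality of Reynaud-Bouret [13]. Let $\nu$ be a Poisson process with finite intensity measure $\pi$. Let $X=\sup_\psi|\int\psi\,d(\nu-\pi)|$, where $\psi$ ranges over a countable family with $|\psi|\le\alpha$ and $\int\psi^2d\pi\le\sigma^2$. Then, with a universal constant $C$,
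$$
\mathbb P\big(X>2\,\mathbb EX+C\sigma\sqrt s+C\alpha s\big)\le e^{-s}\qquad(s>0).
$$
Apply this in finite boxes, and pass to the limit, for $X=\|E\|_{L^2(B_R(y))}$. The test functions are $\psi(q)=\int k(x-q)\cdot f(x)\,dx$, with $f$ in a countable dense subset of the unit ball of $L^2(B_R(y))$.

Here $\mathbb EX\lesssim R^{3/2}$ and $\alpha\le\|k\|_2$. By the Hardy–Littlewood–Sobolev inequality, $\sigma\lesssim\sup\|f\|_{6/5}\lesssim R$. Taking $s=8R$ gives
$$
\mathbb P(X>CR^{3/2})\le e^{-8R}.
$$
Exponential Chebyshev gives the same bound for the event $\int_{B_R(y)}|v|^2d\mu>CR^3$.

These probabilities are summable over $y\in\mathbb Z^3$ and integers $R\ge\ell(y)$. By Borel–Cantelli and summation over dyadic annuli, $W(y,R)$ is almost surely bounded for $R\ge\ell(y)$, already with $u=c=0$. Finally, the expected number of points with $|v|>\ell(q)$ is at most $bM\int e^{-\ell(q)^2/M}dq<\infty$. ∎

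## A Construction of the Box States

A sharp cutoff of $\mu$ would destroy neutrality. We cut off the potential instead, and compensate with a cold fluid.

**Lemma A.1 (Periodic Approximation).** *Let $\mu\in\mathcal H$. There are $A_0$ and $L_1$, depending only on $\mathcal N(\mu)$, with the following property. For every $L\ge L_1$, some $(L,A_0)$-box state $\mu^L$ approximates $\mu$ and satisfies $\mu\le2\mu^L$ on $\{|q|\le L\}$.*

*Proof.* By (6), $V(y,R)\lesssim1$ for $|y|\le20L$ and $R\ge\lambda$. So Lemma 2.7(ii) applies to these balls. Let $u_*=u_{B_{10L}}$, and add a constant to $E$ so that $c_{B_{10L}}=0$. For balls $B\subset B_{20L}$ of radius $R\ge\lambda$, (7) gives
$$
|u_B-u_*|+|c_B|\lesssim\log(40L/R). \tag{19}
$$
By Lemma 2.7(i), $|E(x)|+\nu(B_2(x))\lesssim\lambda^{3/2}$ on $B_{10L}$.

Write $E=-\nabla\phi$, where $\phi$ has mean zero on $B_{4L}$. For $x\in B_{4L}$, the standard potential estimate and (19) give
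$$
|\phi(x)|\lesssim\int_{B_{4L}}\frac{|E(x')|}{|x-x'|^2}\,dx'\lesssim\lambda^{5/2}+\sum_{\substack{\lambda\le\beta\le16L\\ \text{dyadic}}}\beta\log(40L/\beta)\lesssim L .
$$

*Positions.* Let $0\le\chi\le1$ be a smooth cutoff at scale $L$, equal to $1$ on $B_{2L}$ and supported in $B_{3L}$. Put
$$
\theta=(1-L^{-1/2})\chi,\qquad \Phi=g_1*(\theta\nu)+\theta\phi .
$$
Then $-\Delta\Phi=\theta\nu+\sigma-b$, where
$$
\sigma=b(1-\theta)+\big[\theta\rho-\varrho*(\theta\nu)\big]+2\nabla\theta\cdot E-\phi\,\Delta\theta .
$$
The first term is at least $bL^{-1/2}$. The others are $O(\lambda^{3/2}/L)$, and they vanish on $B_{2L-1}$ and outside $B_{3L+1}$. Hence $0\le\sigma\le2b$ for large $L$.

We take $\theta\nu+\sigma\,dq$ as the distribution of positions in the cell $[-5L,5L)^3$, and extend it periodically. Its field is the periodic extension of the compactly supported function
$$
E^L=-\nabla\varrho*\Phi=-\nabla\varrho*g_1*(\theta\nu)+\varrho*(\theta E-\phi\nabla\theta). \tag{20}
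$$

*Velocities.* Let $U(q)=u_{B_\lambda(q)}$ and $U_L=u_*+\chi\,(U-u_*)$. Give the fluid $\sigma\,dq$ the velocity $U_L(q)$. In $\theta\mu$, replace $v$ by $v-U(q)+U_L(q)$. This defines $\mu^L$.

All speeds are $O(\lambda)$. On $\{|q|\le L\}$, the measure $\mu^L$ equals $(1-L^{-1/2})\mu$ plus a fluid of density $bL^{-1/2}$. This gives (2) and $\mu\le2\mu^L$.

*Energy.* Let $B=B_R(y)$, with $y$ in the cell and $\lambda\le R\le L$. Such a ball does not meet the modified region of any other cell. By Jensen's inequality and Fubini's theorem,
$$
\int_B|U-u_B|^2(d\nu+dq)\lesssim\int_{B_{2R}(y)}|v-u_B|^2d\mu\lesssim R^3 .
$$
Choose $u=u_*+\chi(y)(u_B-u_*)$ and $c=\theta(y)c_B$. Then
$$
U_L(q)-u=\chi(q)(U(q)-u_B)+(\chi(q)-\chi(y))(u_B-u_*).
$$
By (19), the last term is $O\big((R/L)\log(40L/R)\big)=O(1)$. Thus $\int_B|v-u|^2d\mu^L\lesssim R^3$.

The same argument bounds the mean square of $\varrho*(\theta E)-c$ on $B$. The other terms of (20) are $O(1+\nu(B_2(x)))$, whose mean square on $B$ is bounded by Lemma 2.7(i). Hence $V^L(y,R)\lesssim1$ for $\lambda\le R\le L$.

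For $R=L$, the chosen $(u,c)$ is within $O(1)$ of $(u_*,0)$. Periodicity therefore extends the bound to all $R\ge L$. Lemma 2.7(ii) finally gives $W^L(y,R)\le A_0$ for all $R\geq\lambda$. ∎

## References

[1] G. Bauer, D.-A. Deckert, D. Dürr, *Maxwell-Lorentz dynamics of rigid charges*, arXiv:1009.3105.

[2] O. E. Lanford III, *The classical mechanics of one-dimensional systems of infinitely many particles I*, Commun. Math. Phys. 9 (1968).

[3] J. Fritz, R. L. Dobrushin, *Non-equilibrium dynamics of two-dimensional infinite particle systems with a singular interaction*, Commun. Math. Phys. 57 (1977).

[4] E. Caglioti, C. Marchioro, M. Pulvirenti, *Non-equilibrium dynamics of three-dimensional infinite particle systems*, Commun. Math. Phys. 215 (2000).

[5] G. Cavallaro, C. Marchioro, C. Spitoni, *Dynamics of infinitely many particles mutually interacting in three dimensions via a bounded superstable long-range potential*, J. Stat. Phys. 120 (2005).

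[6] M. Lewin, *Coulomb and Riesz gases: the known and the unknown*, J. Math. Phys. 63 (2022).

[7] C. Marchioro, M. Pulvirenti, *Time evolution of infinite one-dimensional Coulomb systems*, J. Stat. Phys. 27 (1982).

[8] S. Caprino, G. Cavallaro, C. Marchioro, *The Vlasov–Poisson equation in $\mathbb R^3$ with infinite charge and velocities*, J. Hyperbolic Differ. Equ. 15 (2018).

[9] J. Schaeffer, *Global existence for the Vlasov–Poisson system with steady spatial asymptotic behavior*, Kinet. Relat. Models 5 (2012).

[10] K. Pfaffelmoser, *Global classical solutions of the Vlasov–Poisson system in three dimensions for general initial data*, J. Differential Equations 95 (1992).

[11] D. M. Ambrose, J. P. Kelliher, M. C. Lopes Filho, H. J. Nussenzveig Lopes, *Serfati solutions to the 2D Euler equations on exterior domains*, J. Differential Equations 259 (2015).

[12] R. L. Dobrushin, *Vlasov equations*, Funct. Anal. Appl. 13 (1979).

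[13] P. Reynaud-Bouret, *Adaptive estimation of the intensity of inhomogeneous Poisson processes via concentration inequalities*, Probab. Theory Related Fields 126 (2003).
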